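\documentclass[english]{amsart}
\usepackage{a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\A{\mathsf A}\def\B{\mathsf B}\def\C{\mathsf C}\def\D{\mathsf D}
\def\cA{\mathcal A}\def\cM{\mathcal M}\def\E{\mathbb E}
\def\om{\omega}\def\eps{\varepsilon}\def\ph{\varphi}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Proof of Cardy's formula for fully packed loop configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fully packed loop configurations on the square lattice are shown to obey Cardy's formula. In a half-infinite strip with U-turn boundaries and four marked external links, the proportion of configurations with a given linkage pattern converges to the crossing probability of critical percolation, for every value of the cross-ratio. The proof rests on an exact identity, inspired by an argument of Khristoforov and Smirnov, which expresses this proportion in terms of square ice partition functions, and on an analysis of the quantum group current of the XXZ chain.
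\end{abstract}

\maketitle

\section{Introduction}

A {\it fully packed loop configuration} (FPL configuration) on a rectangular piece of the square lattice is a set of {\it occupied\/} edges such that every vertex lies on exactly two of them. The edges leaving the rectangle are its {\it external links}. The occupied edges form loops and paths, and the paths match the occupied external links in pairs. The basic problem is to find out how often a given matching occurs.

Most work concerns the square on which every second external link is occupied. Zuber \cite{Zu} conjectured formulae for several families of matchings, and Caselli and Krattenthaler \cite{CK} proved two of them by means of rhombus tilings. Their motivation was the conjecture of Razumov and Stroganov \cite{RS}, now a theorem of Cantini and Sportiello \cite{CS}, that the matching is distributed like the one produced by critical bond percolation on a half-infinite cylinder. This correspondence is tied to the alternating boundary conditions, and the cylinder is not the region in which the paths run.

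A more direct relation has long been predicted: on large scales, FPL paths should themselves behave like percolation interfaces (see \cite{BBNY,JK} for the exponents). In particular, under boundary conditions which freeze no part of the region, four external links should be matched according to Cardy's formula \cite{Ca} for that region. For percolation the formula was proved by Smirnov \cite{Sm} on the triangular lattice, and recently in \cite{O1} on the square lattice. FPL configurations are in bijection with square ice, whose height function is now known to converge to the Gaussian free field \cite{O2} (see also \cite{DKLM,ADHLM}). However, FPL paths are not level lines of the height function, and these results do not determine how they connect. The purpose of this paper is to prove Cardy's formula for them in a half-infinite strip.

Let $L$ and $M$ be odd, let $u$ be even with $1<u<L$, and consider the grid with vertices $(x,y)$, $1\le x\le L$, $1\le y\le M$. Let $\A,\B,\C$ be the bottom links at $x=1,u,L$, and let $\D$ be the top link at $x=1$. These four links are occupied. The horizontal links $\A'$ and $\C'$ at the two bottom corners are vacant. On each side, the remaining links are tied together in consecutive pairs. Each pair forms a single edge, a {\it U-turn}, which may be occupied or vacant. Let $P(L,u)$ be the limit, as $M\to\infty$, of the proportion of FPL configurations in which $\A$ is joined to $\B$. We prove in Theorem~\ref{cardy} that
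\begin{equation}\label{main}
P(L,u)\longrightarrow\frac{\Gamma(2/3)}{\Gamma(1/3)^2}\int_0^{\cos^2(\theta/2)}\frac{dt}{(t(1-t))^{2/3}}
\qquad\text{as } L\to\infty,\quad \frac{\pi u}L\to\theta\in(0,\pi).
\end{equation}
Here $\cos^2(\theta/2)$ is the conformal cross-ratio of the four marked points, so this is Cardy's formula.

The proof has two parts. The first is an exact formula for $P(L,u)$ in which no paths appear (Theorem~\ref{exact}). It combines the grouping of configurations into triples, due to Khristoforov and Smirnov \cite{KS}, with a non-local conserved current of the kind studied in \cite{BF,IWWZ}. The quantum group symmetry of FPL configurations found in \cite{JZ} suggests that such a current exists. The second part shows that the current becomes holomorphic in the limit. For this we use lattice versions of the generalised commutation relations of parafermions \cite{ZF}, and the crossing estimates of \cite{DHLRR}. The results of \cite{O1,O2,DKLM,ADHLM} are not needed. The shape of the region is used in the second part, and we do not prove convergence of the paths themselves.

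Section~\ref{prel} fixes notation and recalls known facts. The exact formula is proved in Section~\ref{sexact}. Sections~\ref{sheight} and~\ref{schain} contain the estimates for height functions and for the spin chain, and \eqref{main} is deduced in Section~\ref{scardy}.

\section{Preliminaries}\label{prel}

Throughout, $\om=e^{i\pi/3}$ and $q=\om^2$. The letters $c$ and $C$ denote positive constants.

Call the vertex $(x,y)$ even if $x+y$ is even. Orient occupied edges away from even vertices and towards odd ones, and vacant edges the other way. Then FPL configurations become {\it ice configurations}, in which every vertex has two incoming edges. The links $\A,\C,\D$ point outwards, and $\A',\B,\C'$ point inwards.

The faces of the grid, including the gaps between consecutive external links, are called {\it sites}. The site $(x,y)$ lies north-east of the point $(x,y)$. The {\it height\/} $h$ increases by $1$ when we cross an edge pointing to our left, and decreases by $1$ otherwise. We set $h(0,1)=0$. The sites fall into two {\it classes}, according to the parity of their height. A boundary arc has {\it level\/} $\ell$ if all its sites of the class of $\ell$ have height $\ell$, the others being unconstrained. This is the condition that U-turns impose. Our grid has level $0$ on the left side and on the bottom to the left of $\B$, and level $1$ elsewhere. A {\it domain} is a simply connected region of sites whose boundary is divided into arcs with given levels. It carries the uniform measure on height functions, and it is {\it flat\/} if there is only one level.

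Fix a class. Its sites have a {\it spin}, $+$ or $-$, given by their height modulo $4$. A {\it $+$path\/} is a sequence of diagonally adjacent sites of spin $+$. The height is constant along such a path, so its two sides are conditionally independent. Reflecting the heights inside a $+$circuit in the height of the circuit preserves the measure and the spins. The following is contained in \cite[Proposition~2.1 and Corollary~1.3]{DHLRR}.

\begin{thm}[\sc Duminil-Copin, Harel, Laslier, Raoufi, Ray]\label{rsw}
Raising prescribed heights raises the height function stochastically. In a domain of diameter $O(r)$ bounded by a circuit of height $0$, a rectangle whose sides and distance to the boundary are of order $r$ is crossed the long way by a diagonal path of height $2$ with probability at least $c$, for all large $r$.
\end{thm}

We use it in the following form. The first assertion goes back to \cite{GP}.

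\begin{lem}\label{cross}
Suppose that a domain has at most two consecutive levels, or has just two arcs, whose levels belong to the chosen class and differ by $2$. Then the spins satisfy the FKG lattice condition. Consider a rectangle with a margin around it, both of order $r$, which meet no boundary arcs other than arcs of spin $+$. Count the sites beyond these arcs as $+$. Given the spins outside the margin, the rectangle is crossed the long way by a $+$path with probability at least $c$.
\end{lem}

\begin{proof}
Form the planar graph of the sites of the other class, with diagonal adjacency. Those whose height is fixed by the boundary all have the same height, and we merge them into one vertex. In the dual graph, each arc of the chosen class is one vertex. Given the spins, the other class has constant height modulo $4$ along the edges separating $+$ from $-$, and is otherwise free. By planar duality, the weight of the spins is therefore proportional to $2^{n_++n_-}$, where $n_\pm$ is the cyclomatic number of the subgraph induced on the vertices of spin $\pm$. This number is supermodular in the vertex set, which gives the lattice condition. Replacing the outer spins by $-$, merging $-$vertices, and separating or releasing $+$vertices can only decrease the law. These operations lead to the situation of Theorem~\ref{rsw}.
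\end{proof}

We turn to the transfer matrix. The vertical edges above row $y$ are encoded by $\sigma_x=h(x,y)-h(x-1,y)$, which is $+1$ for an upward edge. The sequences $\sigma\in\{\pm1\}^L$ form an orthonormal basis of $(\mathbb C^2)^{\otimes L}$, with scalar product $(\cdot,\cdot)$. Those with $\sum\sigma_x=m$ span {\it sector}~$m$. We write $\sigma_x$ also for the diagonal operator, and $\sigma^\pm_x$ for the raising and lowering operators. Let $T$ be the matrix counting ice configurations on two consecutive rows with U-turns at both ends. It is symmetric, and it is primitive on each sector. The next result is the case of \cite{Sk} in which both boundary matrices are the identity.

\begin{thm}[\sc Sklyanin]
The matrix $T$ commutes with
\[
H=\sum_{x=1}^{L-1}H_x,\qquad H_x=-\sigma_x^+\sigma_{x+1}^--\sigma_x^-\sigma_{x+1}^+-\tfrac14\sigma_x\sigma_{x+1}.
\]
\end{thm}

Let $\psi$ and $\psi_+$ be the positive unit eigenvectors of $T$ in the sectors $-1$ and $1$. By symmetry they have the same eigenvalue. We rescale $T$, and all counts of configurations with it, so that this eigenvalue is $1$.

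\begin{lem}\label{ground}
The vectors $\psi$ and $\psi_+$ span the eigenspace of the lowest eigenvalue $E_0$ of $H$.
\end{lem}

\begin{proof}
By the Perron--Frobenius theorem, they are the lowest eigenvectors of $H$ in their sectors. Replace $\frac14$ by $t\in[0,\frac14]$. In the eigenbasis of the operators $\sigma_x^++\sigma_x^-$, the off-diagonal entries of $H$ are non-positive, and $H$ is irreducible on both eigenspaces of $\prod(\sigma_x^++\sigma_x^-)$. So each of these has a unique lowest eigenvector, on which $(\sum\sigma_x)^2$ takes a value independent of $t$. At $t=0$ the chain consists of free fermions, and the value is $1$.
\end{proof}

Finally, we define the {\it density} and the {\it current\/} by
\[
\rho_x=\om^{\sigma_1+\dots+\sigma_{x-1}}\sigma_x^+,\qquad j_x=\tfrac{\sqrt3}2\rho_{x+1}-i[H_x,\rho_{x+1}].
\]
We write $\rho(f)=\sum f(x)\rho_x$, similarly for other operators, and $\nabla f(x)=f(x+1)-f(x)$. A computation on two positions gives $[H_x,\rho_x+\rho_{x+1}]=\frac{i\sqrt3}2(\rho_x-\rho_{x+1})$. Hence
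\begin{equation}\label{cont}
[H,\rho(f)]=i\,j(\nabla f)+\tfrac{i\sqrt3}2\big(f(1)\rho_1-f(L)\rho_L\big).
\end{equation}

\section{Proof of the exact formula}\label{sexact}

Reverse the outer half of $\D$, so that it points inwards. A {\it defect configuration at the edge $z$} is an orientation of all half-edges with the following properties. Both halves of $z$ point to its midpoint, the halves of every other edge agree, every vertex has two incoming half-edges, and the outer halves of the six links point as prescribed. Thus $z$ is an inner edge or a {\it boundary edge}, by which we mean a U-turn or one of $\A',\B,\C',\D$. The occupied half-edges join the midpoint of $z$ to $\A$, $\B$ or $\C$. We set $g=0$, $\om^{-1}$ or $1$, respectively.

Let $v$ be an end vertex of $z$, and reverse the half of $z$ at $v$. Now $v$ has three incoming edges, and the heights are well defined if we cut the plane along the horizontal half-line to the right of $v$. Let $a$ be the site preceding $z$ counterclockwise around $v$. Let $k=-2,-1,0,1$ according as $z$ is the top, left, bottom or right edge of $v$. The {\it weight at $v$} of the defect configuration is $\om^{h(a)+k}$. The three defect configurations which lead to the same orientation form a {\it triple at $v$}.

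\begin{lem}\label{triple}
In every triple, the weights add up to $0$, and so do the weights multiplied by $g$. If $z$ is an inner edge, the weights at its two ends add up to $0$.
\end{lem}

\begin{proof}
Go counterclockwise from one incoming edge at $v$ to the next. Either $h(a)$ and $k$ both increase by $1$, or we pass the outgoing edge, and then $h(a)$ is unchanged and $k$ increases by $2$. So the weights are proportional to $1,q,q^2$.

If $v$ is even, the outgoing edge is its only occupied edge, and $g$ is constant on the triple. If $v$ is odd, three paths start at $v$. When two of them close up, $g$ is again constant. Otherwise they lead to $\A,\B,\C$ in cyclic order, and $q\om^{-1}+q^2=0$.

For a vertical edge with height $b$ on its left, the weights are $\om^b$ at the upper end and $\om^{b-3}$ at the lower end. For a horizontal edge with height $b$ below it, they are $\om^{b+1}$ at the left end and $\om^{b-2}$ at the right end.
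\end{proof}

For a boundary edge $z$, the sum $c_z$ of the weights at its ends does not depend on the configuration. It is listed below, together with the values of $g$ that planarity allows.
\[
\begin{array}{|l|c|c|}\hline
z&c_z&g\\\hline\hline
\text{U-turn on the left}&-i\sqrt3&0,\ 1\\
\A'&\om^{-1}&0\\
\text{U-turn between $\A$ and $\B$}&1+\om^{-1}&0,\ \om^{-1}\\
\B&1&\om^{-1}\\
\text{U-turn between $\B$ and $\C$}&1+\om&\om^{-1},\ 1\\
\C'&\om&1\\
\text{U-turn on the right}&i\sqrt3&0,\ 1\\
\text{U-turn on the top}&-1-\om^{-1}&0,\ 1\\
\D&-1&0,\ 1\\\hline
\end{array}
\]
The boundary edges from $\A'$ to $\C'$ are the {\it bottom edges}.

For odd $y$, let $\Xi_y$ be the vector in sector $1$ which counts the ice configurations on the first $y$ rows according to the edges above them. Let $\Xi^z_y$ be the corresponding vector in sector $-1$ for a defect at a boundary edge $z$ in these rows, a condition which we write as $z\le y$. Summing Lemma~\ref{triple} over these rows, we get, for every vector $\xi$,
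\begin{equation}\label{flux}
\sum_{z\le y}c_z\,(\Xi_y^z,\xi)=(\Xi_y,\rho(1)\xi).
\end{equation}
The numbers $m_z=(\Xi^z_y,\psi)\ge0$ do not depend on $y$. We put $\cM=\sum m_z\re c_z$, summed over the bottom edges.

\begin{thm}\label{exact}
The limit $P(L,u)$ exists, and
\[
P(L,u)=\frac1\cM\Big(\frac{m_\B}2+\sum_z m_z\re c_z\Big),
\]
where $z$ runs over the bottom edges to the right of $\B$.
\end{thm}

\begin{proof}
Since $T$ is primitive, the law of the first $K$ rows converges as $M\to\infty$, whatever is prescribed at the top in sector $1$. With probability tending to $1$ as $K\to\infty$, the sequence $(+,+,-,+,-,\dots,+,-)$ occurs above an odd row among them. Only one of these edges is occupied, so whether $\A$ is joined to $\B$ is decided below it. Hence $P(L,u)$ exists. For a defect on the top side, it is also the limit of the probability that $g=1$.

Let $Z_z$ be the number of defect configurations at $z$. Sum Lemma~\ref{triple} over all vertices and take real parts. By the table,
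\begin{align*}
\sum_{z\text{ bottom}}Z_z\re c_z&=\sum_{z\text{ top}}Z_z|\re c_z|,\\
\frac{Z_\B}2+\sum_{z\text{ bottom, right of }\B}Z_z\re c_z&=\big(P(L,u)+o(1)\big)\sum_{z\text{ top}}Z_z|\re c_z|.
\end{align*}
For the bottom edges, the $Z_z$ are asymptotically proportional to the $m_z$.
\end{proof}

\section{Proof of three estimates for height functions}\label{sheight}

\begin{lem}\label{ltwo}
If $y\ge\eps L$, then $\|\Xi_y\|\le C_\eps\,(\Xi_y,\psi_+)$.
\end{lem}

\begin{proof}
For $y,y'\ge\eps L$, the number $W(y,y')=(\Xi_y,\Xi_{y'})$ counts the height functions in a rectangle with $y$ rows below and $y'$ rows above a central row. We write $\asymp$ for equality up to a factor independent of $y,y'$ and a factor between $1/C_\eps$ and $C_\eps$.

To {\it pin\/} a set means to give spin $+$ to all its sites of a chosen class. Suppose that the set is surrounded by a collar which is the same for all $y,y'$, and in which Lemma~\ref{cross} provides separating $+$paths with probability at least $c_\eps$. Let $p$ be the probability of the pinning when all spins beyond the collar are $+$. It does not depend on $y,y'$. By the lattice condition, the unconditional probability is at most $p$. Conditioning on the outermost separating paths shows that it is at least $c_\eps p$. So pinning preserves the count up to $\asymp$.

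Let the {\it window\/} be the part of the left side within distance $\eps L/2$ of the central row. Glue the rectangle to its mirror image along the window, and release the heights in the window. This gives a domain with two slits. Let $W'$ be its count. Pin at level $0$ the window and the columns next to it. Then the two halves become independent, each being the original rectangle with one column pinned along the window. Thus $W'\asymp W^2$. In the glued domain the central row ends at level $1$ on both sides. So we may instead pin it and the two adjacent rows at level $1$, which shows that $W'\asymp a(y)a(y')$ for some function $a$.

Consequently $W(y,y)W(y',y')\le C_\eps W(y,y')^2$. Now let $y'\to\infty$.
\end{proof}

Put $\theta_x=\pi(x-1)/(L-1)$.

\begin{lem}\label{near}
Let $f(x)$ be a fixed smooth function of $\theta_x$. Consider a rectangle of width $L$ and height at least $\eps_0L$, with at most four boundary arcs, whose levels differ by at most $2$. Let $\ell(x)$ be the level of the bottom side at $x$. Then
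\[
\E\Big|\sum_{x=1}^{L-1}\nabla f(x)\big(h(x,y)-\ell(x)\big)\Big|^2\longrightarrow0\qquad\text{as }y/L\to0,
\]
uniformly over such rectangles.
\end{lem}

\begin{proof}
By summation by parts, it suffices to treat $L^{-1}\sum_{x\in I}(h(x,y)-\ell(x))$ uniformly in the interval $I$.

Consider first any flat domain of level $0$ and spin $+$, and two sites $a,b$ within distance $y$ of its boundary. Put $d=1+|a-b|$. We claim that
\begin{equation}\label{cov}
\E\,h(a)h(b)\le C\big(1+\log_+(y/d)\big)\min\big(1,(y/d)^c\big).
\end{equation}
Starting from the boundary, take repeatedly the outermost circuit of the opposite spin surrounding both sites. Let $n$ be the number of these circuits. By reflection, their heights perform a simple random walk with steps $\pm2$, independent of the circuits. Inside the last one, reveal the outermost opposite circuits around $a$ and around $b$, if there are any, and everything outside them. Then $h(a)$ and $h(b)$ are conditionally independent, and their conditional means are within $2$ of the last value of the walk.

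By Lemma~\ref{cross}, each step has probability at least $c$ of halving the distance from $a$ to the current circuit, since a path of the current spin may approach $a$ from that circuit. Once this distance is below $d/4$, each step has probability at least $c$ of being the last, since such a path may separate $a$ from $b$. So $\E\,n\le C(1+\log_+(y/d))$, also conditionally on the exterior of the first circuit. By reflection, the configurations in which a $+$path attached to the boundary separates $a$ from $b$ contribute nothing. By Lemma~\ref{cross}, the others have probability $O((y/d)^c)$. This proves \eqref{cov}, and with it the lemma for flat domains.

In the general case, cut $I$ into $O(1/\delta)$ pieces $J$ of length at most $\delta L$ on which $\ell$ is constant. Consider one piece, and normalise $\ell=0$ on it. The measure lies stochastically between the flat measures of levels $\pm2$. So the part of $L^{-1}|\sum_Jh|$ exceeding $3\delta$ tends to $0$ in $L^2$. In particular, the pieces within distance $\sqrt\delta L$ of a corner or of the end of an arc contribute $O(\sqrt\delta)+o(1)$ in total.

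For any other piece, the measure is dominated by the one with level $0$ within distance $\sqrt\delta L$ of $J$ and level $2$ elsewhere. Under the latter, a $+$path attached to the bottom encloses $J\times\{y\}$ with probability $1-O(\delta^c)$, and \eqref{cov} applies inside the outermost such path. So the positive part of $L^{-1}\sum_Jh$ has $L^2$ norm $O(\delta^{1+c/2})+o(1)$. The same holds for the negative part. Sum over the pieces and let $\delta\to0$.
\end{proof}

A {\it local operator\/} is one which acts on finitely many positions and preserves $\sum\sigma_x$. We write $O_x$ for the translates of $O$.

\begin{lem}\label{local}
There is a state $\<\cdot\>$ on local operators, invariant under translations and under $\sigma\mapsto-\sigma$, such that $(\psi,O_x\psi)\to\<O\>$ as $\min(x,L-x)\to\infty$. Moreover, $\<O'O_x\>\to\<O'\>\<O\>$ as $|x|\to\infty$.
\end{lem}

\begin{proof}
The numbers $\psi(\sigma)^2$ give the law of a row of the doubly infinite strip. The corresponding statement for ice configurations is standard (see \cite{GL}). Indeed, flat measures converge by monotonicity as the domain grows. By Lemma~\ref{cross}, a box far from the boundary is surrounded, with high probability, by large circuits of either class. This gives convergence, invariance and mixing. By the ergodic theorem, the oscillation of $h$ on a box of radius $r$ is $o(r)$ in probability.

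It remains to treat an operator $O$ which replaces a pattern $\alpha$ on an interval by a pattern $\beta$ with the same sum. Take a box extending to distance $r$ above the interval and on both sides of it. Given the heights on the rest of its boundary, let $n_\alpha$ and $n_\beta$ be the numbers of ways to fill it for the two patterns. Both are positive if the oscillation is $o(r)$, since Lipschitz functions can be extended. Let $Y=n_\alpha/n_\beta$ if the row shows $\beta$, and $Y=0$ otherwise. This is a bounded local function of the ice configuration. The vector $O\psi-\E[Y\mid\sigma]\,\psi$ counts the configurations above the row which start with $\alpha$ and have $n_\beta=0$. Its squared norm is at most the probability of this event, which is small for large $r$. So $(O'^*\psi,O_x\psi)$ is uniformly close to the expectation of a product of two local functions, one on each side of the row. Both assertions follow.
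\end{proof}

\section{Proof of the estimate for the spin chain}\label{schain}

For an integer $n$, let $Q_n$ be the entrywise real part of the matrix $\rho(e^{in\theta_x})$, restricted to sector $-1$. On this sector $\rho_1$ and $\rho_L$ are real, so the boundary terms in \eqref{cont} have real part $0$. In particular, $Q_0$ commutes with $H$, and $Q_0\psi=\lambda\psi_+$ for some $\lambda$. The real part of \eqref{flux} gives
\begin{equation}\label{mass}
\cM=\lambda\,(\Xi_y,\psi_+).
\end{equation}
The aim of this section is the following result.

\begin{thm}\label{modes}
We have $\lambda\ge cL^{2/3}$, and $\|Q_n\psi\|=o(L^{2/3})$ for every fixed $n\ge1$.
\end{thm}

A {\it field\/} is a family $X_x=\om^{\sum_{y<x-r}\sigma_y}\tilde X_x$, where $\tilde X_x$ is the translate to $[x-r,x+r]$ of a fixed operator raising $\sum\sigma_y$ by $2$. Examples are $\rho$ and $j$. When $|x-y|$ is large enough, two fields satisfy
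\begin{equation}\label{exch}
X_xY_y=q^{\sgn(x-y)}Y_yX_x,\qquad X_x^*Y_y=q^{-\sgn(x-y)}Y_yX_x^*.
\end{equation}
A product of equally many fields and adjoints is local, so $\<\cdot\>$ applies to it. We write $\Omega$ for the vector $\psi$ on a chain which is centred at $0$ and whose length tends to infinity before any other limit is taken. For a scale $R$, we put $X[\ph]=R^{-2/3}X(\ph(\cdot/R))$.

Let $f_k(x)=f(x)e^{ikx}$ and $w(k)=|\cot(k/2)|^{2/3}$, and define
\[
S^{XY}(f)=\int_0^\pi w(k)X(f_k)^*Y(f_k)\,dk+\int_{-\pi}^0w(k)Y(f_k)X(f_k)^*\,dk.
\]
Let $S_\delta^{XY}(f)$ be the same expression with $w$ multiplied by a continuous cutoff which is $1$ for $|k|\le\delta$ and $0$ for $|k|\ge2\delta$.

\begin{lem}\label{sum}
In $S^{XY}(f)$, the coefficient of $\overline{f(x)}f(y)$ vanishes when $|x-y|$ is large enough. Hence $\|S^{XY}(f)\|\le C\|f\|_2^2$. If $f$ is supported on an interval of length $R$, then $\|X(f)\|\le CR^{1/6}\|f\|_2$.
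\end{lem}

\begin{proof}
For large $d=y-x$, the coefficient is, by \eqref{exch}, a multiple of $\int_{-\pi}^\pi w(k)\om^{\sgn k}e^{ikd}dk$. This vanishes, because $w(k)\om^{\sgn k}$ is the boundary value of $((1+z)/(1-z))^{2/3}$, which is in the Hardy space $H^1$. Negative $d$ is similar. For the last claim, translate the support to $[0,R]$. For any vector $\xi$, Sobolev's inequality gives
\begin{equation}\label{sob}
\|X(f)\xi\|^2\le CR\int_0^{1/R}\big(\|X(f_k)\xi\|^2+\|X((xf/R)_k)\xi\|^2\big)\,dk.
\end{equation}
On this range $w(k)\ge cR^{2/3}$, and the claim follows.
\end{proof}

Thus $X[\ph]$ is bounded uniformly in $R$, and it has norm $O(r^{2/3})$ if $\ph$ is a bump of width $r$. By dyadic decomposition, we may allow all smooth $\ph$ which are $O(1/|x|)$.

We abbreviate $[ab]=i(x_a-x_b)$ and take principal powers.

\begin{lem}\label{two}
There is a positive semidefinite Hermitian form $\cA$ on fields such that, as $R\to\infty$, both $\<X[\bar\ph_1]^*Y[\ph_2]\>$ and $\<Y[\ph_1]X[\bar\ph_2]^*\>$ converge to
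\[
\cA(X,Y)\iint[12]^{-2/3}\ph_1(x_1)\ph_2(x_2)\,dx_1dx_2 .
\]
In particular, $X[\ph]\Omega\to0$ and $X[\bar\ph]^*\Omega\to0$ if $\ph$ has only non-negative frequencies.
\end{lem}

\begin{proof}
By polarisation, assume $X=Y$. Write $\<X_d^*X_0\>=\int e^{ikd}d\mu$ and $\<X_0X_d^*\>=\int e^{ikd}d\tilde\mu$, with positive measures $\mu,\tilde\mu$. Let
\[
\Phi_\mu(z)=\int\frac{e^{ik}+z}{e^{ik}-z}\,d\mu(k),\qquad|z|<1.
\]
The functions $\Phi_\mu$ and $\Phi_{\tilde\mu}$ have non-negative real parts, and $\Phi_\mu-q\Phi_{\tilde\mu}$ is a polynomial by \eqref{exch}. So $|\arg(\om^{-1}\Phi_\mu+b)|<\pi/6$ for a large constant $b$, and the cube of this function has positive real part. By the Herglotz representation, $1-z$ times the cube has a non-tangential limit $a^3\ge0$ at $z=1$. Hence $(1-z)^{1/3}\Phi_\mu\to\om a$ and $(1-z)^{1/3}\Phi_{\tilde\mu}\to\om^{-1}a$.

The real parts are Poisson integrals. It follows first that $\mu$ and $\tilde\mu$ give mass $O(t^{2/3})$ to $[-t,t]$. It follows next that $R^{2/3}\mu(dp/R)$ and $R^{2/3}\tilde\mu(dp/R)$ converge to the same multiple of $|p|^{-1/3}dp$, restricted to $p<0$ and to $p>0$, respectively. Taking Fourier transforms gives the claim.
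\end{proof}

The next lemma carries the form $\cA$ over to other states. For $0\ne\ph\in C_c^\infty$, Lemma~\ref{two} shows that
\begin{equation}\label{kappa}
\int_0^\infty\Big(\frac2p\Big)^{2/3}\lim_{R\to\infty}\big\<X[\ph_p]^*Y[\ph_p]+Y[\ph_{-p}]X[\ph_{-p}]^*\big\>\,dp=\kappa\,\cA(X,Y),
\end{equation}
where $0<\kappa<\infty$ depends only on $\ph$.

\begin{lem}\label{low}
Let $f=\ph(\cdot/R)$. Let $\<\cdot\>_R$ be states with $R^{-1}\sum|f(x)|^2(\<O_x\>_R-\<O\>)\to0$ for every local $O$. Then $R^{-1}\<S^{XY}_\delta(f)\>_R\to\kappa\,\cA(X,Y)$, as first $R\to\infty$ and then $\delta\to0$.
\end{lem}

\begin{proof}
Assume again $X=Y$. By Lemma~\ref{sum}, $S$ is a sum of terms of bounded range. The two weight functions in $S-S_\delta$ are continuous on the circle. Approximating them uniformly by trigonometric polynomials, we see that $S-S_\delta$ is also such a sum, up to an arbitrarily small multiple of $\|f\|_2^2$. So we may replace $\<\cdot\>_R$ by $\<\cdot\>$.

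The range $|k|\le P/R$ gives \eqref{kappa} as $P\to\infty$. The range $P/R\le k\le2\delta$ contributes at most
\[
CR\iint w(k)\,(1+R|k'-k|)^{-9}\,d\mu(k')\,dk.
\]
Since $\mu([-t,t])=O(t^{2/3})$, the part $k'<k/2$ is $O(P^{-3})$. The part $k'\ge k/2$ is at most $C\int_{(0,4\delta]}w\,d\mu+o(1)$. This is small with $\delta$, because $\int_{(0,\pi)}w\,d\mu<\infty$ by Lemma~\ref{sum} and Fatou's lemma. Negative $k$ is similar.
\end{proof}

\begin{lem}\label{pos}
We have $\cA(\rho,j)>0$.
\end{lem}

\begin{proof}
By Lemma~\ref{ground}, $\<\rho_d^*[H,\rho_0]\>$ and $\<\rho_0[H,\rho_d^*]\>=-\<[H,\rho_0]\rho_d^*\>$ are the Fourier coefficients of positive measures $\nu$ and $\tilde\nu$. Let $f=\ph(\cdot/R)$. By \eqref{cont} and Lemma~\ref{two}, $R^{-1/3}\int|\hat f|^2d\nu$ converges to a positive multiple of $\cA(\rho,j)$, and the same holds for $\tilde\nu$. So $\cA(\rho,j)\ge0$.

Suppose that it is $0$. Then both measures give mass $o(t^{5/3})$ to $[-t,t]$. Hence $\Phi_\nu(r)=\Phi_\nu(1)+o((1-r)^{2/3})$ with $\Phi_\nu(1)$ imaginary, and likewise for $\tilde\nu$. By \eqref{exch}, $\Phi_\nu+q\Phi_{\tilde\nu}$ is a constant plus $2\gamma z$, where $\gamma$ is the expectation of
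\[
\rho_0^*[H_0,\rho_1]-q[H_0,\rho_1]\rho_0^*=\Pi_{++}-\om^{-1}\Pi_{--}+\om\,(\Pi_{+-}+\Pi_{-+}-\sigma_0^-\sigma_1^+).
\]
Here the $\Pi$'s project on the values of $(\sigma_0,\sigma_1)$. By the symmetry $\sigma\mapsto-\sigma$ and the Cauchy--Schwarz inequality, $\gamma=b\om=b(1+q)$ with $b\ge\frac12$.

Put $G(z)=\Phi_\nu(z)-\Phi_\nu(1)+2b(1-z)$, and define $\tilde G$ in the same way. Both have positive real part, and $G+q\tilde G=0$. So $G$ takes values in a sector of angle $2\pi/3$. Harnack's inequality for a rotation of $G^{3/2}$ gives $|G(r)|\ge c(1-r)^{2/3}$, a contradiction.
\end{proof}

\begin{lem}\label{four}
Let $X_1,\dots,X_4$ be fields, and put $\cA_{ab}=\cA(X_a,X_b)$. As $R\to\infty$, the expectation $\<X_1[\bar\ph_1]^*X_2[\bar\ph_2]^*X_3[\ph_3]X_4[\ph_4]\>$ converges to the integral of $\prod\ph_a(x_a)$ against
\[
F=\frac{[12]^{2/3}[34]^{2/3}}{[13]^{2/3}[14]^{2/3}[23]^{2/3}[24]^{2/3}}\Big(\alpha+\beta\frac{[14][23]}{[12][34]}\Big),
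\]
where $\alpha=\cA_{14}\cA_{23}$ and $\beta=\cA_{14}\cA_{23}-\cA_{13}\cA_{24}$.
\end{lem}

\begin{proof}
Pass to a subsequence along which the expectations converge to tempered distributions, for all fields in the span of the $X_a$ and all orders of the four factors. By Lemma~\ref{sum}, a smooth cutoff to $|x_a-x_b|<r$ contributes $O(r^{-1}r^{4/3})$. So the limits are determined by their restrictions to the complement of the diagonals.

Let $e_1=e_2=-1$ and $e_3=e_4=1$, and let $m$ be large. Multiply each limit by $\prod[ab]^{2m-2e_ae_b/3}$, taken over the pairs in which $a$ stands to the left of $b$. By \eqref{exch}, the result does not depend on the order. If $x_a$ is placed last, the multiplier extends analytically to $\operatorname{Im}x_a>0$. So, by Lemma~\ref{two}, the result annihilates test functions with non-negative frequencies in $x_a$. Placing $x_a$ first gives the same for non-positive frequencies. Hence the result is a polynomial.

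Each limit is therefore $\prod[ab]^{2e_ae_b/3}$ times one rational function $K$, which is translation invariant and has poles only on the diagonals. We use the bound $O(r^{2/3})$ for bumps three times. Two small bumps show that the only possible poles are simple ones along $x_1=x_2$ and $x_3=x_4$. Scaling all four bumps up and down shows that $K$ is homogeneous of degree $0$. One large bump shows that $K$ stays bounded when one variable tends to infinity. So $[12][34]K$ is a translation invariant quadratic form without square terms, and hence a combination of $[12][34]$ and $[14][23]$. This gives the stated shape of $F$.

We have $K=\alpha$ on $x_2=x_3$ and $K=\alpha-\beta$ on $x_2=x_4$. So $\alpha-\beta$ is the value of $\alpha$ with $X_3$ and $X_4$ exchanged, and it remains to find $\alpha$. If the pair $x_1,x_4$ is moved to infinity, $F$ tends to $\alpha[14]^{-2/3}[23]^{-2/3}$. Fix a bump $\chi$, and consider operators in the span of the products $X[\chi]^*Y[\chi]$. Their covariance with distant translates thus converges to a form with coefficients proportional to $\alpha-\cA_{14}\cA_{23}$. This form is positive semidefinite, being the limit at infinity of a positive definite function of the translation.

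Now let all $X_a$ be equal to $X$, with $\cA(X,X)>0$. By Lemma~\ref{local}, the states given by the normalised vectors $X[\chi]\Omega$ satisfy the hypothesis of Lemma~\ref{low} when $\chi$ and $\ph$ have disjoint supports. Keep only the range $|k|\le P/R$ in $S_\delta^{XX}$, move $\chi$ to infinity, and let $P\to\infty$. By \eqref{kappa}, this gives $\kappa\alpha/\cA(X,X)\le\kappa\cA(X,X)$. If $\cA(X,X)=0$, then $\alpha=0$ by Lemma~\ref{two}. In either case the form vanishes on $X[\chi]^*X[\chi]$. These products span the space, so the form vanishes identically.
\end{proof}

\begin{lem}\label{speed}
There is $c_0>0$ such that $\cA(j-c_0\rho,j-c_0\rho)=0$.
\end{lem}

\begin{proof}
We first show that $j[\ph]\Omega$ has energy $O(1/R)$, up to an arbitrarily small error in norm. Write $Z(t)=e^{itH}Ze^{-itH}$, and $\<j_d^*j_0(t)\>=\int e^{ikd+iEt}d\mu(k,E)$. Let $\zeta\in C_c^\infty(0,\infty)$ be non-negative and let $\tau\ge1$. Let $Z=\tau^{-2/3}j(\chi(\cdot/\tau))$, where $\chi$ is a bump with $\hat\chi\ne0$ on $[-1,1]$. Integrating $Z(\tau t)$ against the Fourier transform of $\zeta$, we obtain a bounded operator $Z'$ with $Z'\Omega=\zeta(\tau(H-E_0))Z\Omega$. By Lemma~\ref{ground}, $Z'^*\Omega=0$.

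The factor $\om^{\sum\sigma_y}$ in a field commutes with all terms of $H$ but one. Hence, by the Lieb--Robinson bound \cite{LR}, $Z(t)$ and the translate $Z_d^*$ satisfy \eqref{exch} up to an error $O(e^{-c|d|})$ when $|d|\ge C(\tau+|t|)$. It follows that $\<Z_d^*Z'\>=O((1+|d|/\tau)^{-2})$. So the $k$-marginal of $\zeta(\tau E)\,d\mu$ has density $O(\tau^{1/3})$ on $|k|\le1/\tau$.

Consider now $\|j[\ph]\Omega\|^2$. Energies above $E_1$ contribute $O(E_1^{-2})$, because $[H,j]$ is a field. By Lemma~\ref{two}, the frequencies $|k|>1/(\delta R)$ contribute little if $\delta$ is small. Summing over dyadic $\tau\le\delta R$, we find that the remaining part with energy at least $E_1/(\delta R)$ is $O_{E_1}(\delta^{1/3})$. This proves the first claim. Since $R[H,\rho[\ph]]$ is bounded, the same claim holds for $\xi=\rho[\ph_2]j[\ph_1]\Omega$, for all $\ph_1,\ph_2\in C_c^\infty$.

Let $\ph_3(x)=(1+ix)^{1/3}(x+i)^{-2}$ and $\ph_4(x)=1/(2\pi i(x-i))$. Integrating $F$ against $\ph_4$ sets $x_4=i$, so that $[34]=1+ix_3$. If $\beta=0$, then $\ph_3F$ is analytic for $\operatorname{Im}x_3>0$, and its integral vanishes. Hence $\eta=\rho[\ph_3]\rho[\ph_4]\Omega$ tends to $0$. By \eqref{cont},
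\[
R(H-E_0)\eta=i\big(j[\ph_3']\rho[\ph_4]+\rho[\ph_3]j[\ph_4']\big)\Omega+o(1),
\]
and this is bounded. By the first claim, its scalar product with $\xi$ tends to $0$.

We compute the same limit from Lemma~\ref{four}, with $(X_1,X_2)=(j,\rho)$. Let $\Delta=\cA(\rho,\rho)\cA(j,j)-\cA(\rho,j)^2$. Then $\beta=-\Delta$ for $(X_3,X_4)=(j,\rho)$, and $\beta=\Delta$ for $(X_3,X_4)=(\rho,j)$. We have to integrate $\ph_3(\partial_3F_{j\rho}+\partial_4F_{\rho j})$ over $x_3$, at $x_4=i$. The derivatives of $[34]^{-1/3}$ produce a simple pole at $x_3=i$, and everything else is analytic in the upper half-plane. The residue is a non-zero constant times $\Delta\,[12]^{-1/3}[14]^{-1/3}[24]^{-1/3}$. Hence $\Delta=0$. By Lemma~\ref{pos}, we may take $c_0=\cA(\rho,j)/\cA(\rho,\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modes}]
By Lemma~\ref{local}, Lemma~\ref{low} applies to the vector $\psi$, with $R=L$ and $\ph\in C_c^\infty(0,1)$. Let $X=j-c_0\rho$. Lemma~\ref{speed}, together with \eqref{sob} and its analogue for adjoints, shows that $X[\ph]\psi\to0$ and $X[\ph]^*\psi\to0$. By Lemma~\ref{sum}, this extends to all continuous $\ph$ on $[0,1]$. So the real part of \eqref{cont} gives
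\begin{equation}\label{ladder}
\Big(H-E_0+\frac{\pi c_0n}L\Big)Q_n\psi=o(L^{-1/3}),\qquad n\in\mathbb Z.
\end{equation}
Since $H\ge E_0$, the assertion for $n\ge1$ follows.

Suppose that $\lambda=o(L^{2/3})$ along a subsequence, on which we may assume that all limits below exist. By \eqref{ladder}, the vectors $L^{-2/3}Q_{-n}\psi$, $n\ge0$, are asymptotically orthogonal. Let $p_n$ be the limits of their squared norms, so that $p_0=0$.

On sector $-3$, the matrix $q\rho_L$ is real. So the boundary terms in \eqref{cont} drop out of the real part of $\rho(e^{is\theta_x})$ on that sector when $s\in\frac23+\mathbb Z$. Apply the transposes of these real parts to $\psi$. We obtain \eqref{ladder} with $-s$ in place of $n$. Hence only the vectors with $s=n+\frac23$, $n\ge0$, survive, and we define $\tilde p_n$ accordingly.

Let $f$ be a smooth function of $\theta_x$ supported in $(0,\pi)$, and extend it by $0$ to $(-\pi,\pi)$. Expanding it in either family of exponentials expresses $\rho(f)$ through the above real parts. Thus, up to a common constant, the limits of $L^{-4/3}\|\rho(f)\psi\|^2$ and $L^{-4/3}\|\rho(f)^*\psi\|^2$ are the integrals of $\overline{f(\theta')}f(\theta)$ against the distributions $\sum p_ne^{-int}$ and $\sum\tilde p_ne^{i(n+2/3)t}$, where $t=\theta'-\theta$. By \eqref{exch}, the first is $q^{-\sgn t}$ times the second for $0<|t|<\pi$. With $z=e^{-it}$, this reads
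\[
(1-z)^{2/3}\sum_{n\ge0}p_nz^n=(1-1/z)^{2/3}\sum_{n\ge0}\tilde p_nz^{-n},\qquad|z|=1,\quad z\ne\pm1.
\]
The two sides therefore define one holomorphic function on the sphere minus $\pm1$. Lemma~\ref{sum}, applied to bumps of width $1/N$, gives $\sum_{n\le N}(p_n+\tilde p_n)=O(N^{2/3})$. So the function is $O(|1-|z||^{-2/3})$ near the circle, and both singularities are removable. It is thus the constant $p_0=0$. Consequently $\rho[\ph]\psi\to0$ and $\rho[\ph]^*\psi\to0$ for every $\ph\in C_c^\infty(0,1)$.

Now consider $L^{-1}\re(\psi,S_\delta^{\rho j}(f)\psi)$, with $f=\ph(\cdot/L)$. The range $|k|\le P/L$ contributes $o(1)$. For $k>0$, Lemma~\ref{ground} and \eqref{cont} give $i(\rho(f_k)\psi,j(\nabla f_k)\psi)\ge0$. Since $\nabla(f_k)=(e^{ik}-1)f_k+e^{ik}(\nabla f)_k$, it follows that
\[
\re\big(\rho(f_k)\psi,j(f_k)\psi\big)\le C\|\rho(f_k)\psi\|\Big(k\|j(f_k)\psi\|+\frac1k\|j((\nabla f)_k)\psi\|\Big).
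\]
The same holds for the adjoints when $k<0$. By the Cauchy--Schwarz inequality and Lemma~\ref{sum}, the range $P/L\le|k|\le2\delta$ contributes at most $C(\delta+1/P)$. This contradicts Lemmas~\ref{low} and~\ref{pos}.
\end{proof}

\section{Proof of Cardy's formula}\label{scardy}

For a bottom edge $z$, let $\theta_z$ be the value of $\theta_x$ at one of its ends. By the table, the sum of the $m_z$ over the bottom edges is at most $2\cM$. By \eqref{mass}, Lemma~\ref{ltwo} and Theorem~\ref{modes},
\begin{equation}\label{norm}
L^{2/3}\|\Xi_y\|\le C_\eps\cM\qquad\text{for }y\ge\eps L.
\end{equation}

\begin{lem}\label{fourier}
For every $n\ge1$, we have $\sum m_z\re(c_ze^{in\theta_z})=o(\cM)$, the sum being over the bottom edges.
\end{lem}

\begin{proof}
Let $\E_z$ denote expectation in the half-infinite strip with a defect at the boundary edge $z$. Such a defect is a jump of the boundary level by $2$, and altogether three consecutive levels occur. So Lemma~\ref{near} applies. For a function $f$ as in that lemma, let $N=\frac12\sum f(x)\sigma_x-\frac12f(u)$, evaluated above row $y$. Summation by parts shows that, as $y/L\to0$, the variable $N$ is close in $L^2$ to
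\begin{itemize}
\item $-f(x)$, if there is a defect $z\le y$ with abscissa $x$;
\item $0$, if the defect lies above row $y$, or if there is none.
\end{itemize}

We first bound the contribution of the sides. Fix a small $\eps_0$ and an odd $y_0\sim\eps_0L$. Let $V_-$ and $V_+$ be the sums of $m_z$ over the U-turns $z\le y_0$ on the left and on the right. By \eqref{norm} and Lemma~\ref{sum}, the right-hand side of \eqref{flux} at $y_0$ is $O(\cM)$ whenever $\|\xi\|\le1$. The choice $\xi=\psi$ gives $V_+-V_-=O(\cM)$. Next take $f=\theta_x/\pi$, and let $\xi$ be $\psi$ times the indicator of $N<-\frac12$ above row $y_0$. If $\eps_0$ is small enough, this event has probability at most $\frac13$ for $z$ on the left and at least $\frac23$ for $z$ on the right. Hence $2V_+-V_-\le C\cM$, and so $V_\pm=O(\cM)$.

Now let $f=e^{in\theta_x}$, and let $y\sim\eps L$ be odd, with $\eps<\eps_0$. Sum Lemma~\ref{triple} over the first $y_0$ rows, with $\psi$ placed on top, after multiplying each triple by $N$. For vertices in the first $y$ rows we evaluate $N$ on the upper halves of the edges above row $y$, and for the other vertices on the lower halves. Then $N$ is constant on every triple. The two evaluations differ only when the defect is the $x$-th of these edges, and then they differ by $f(x)$. We obtain
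\[
(\Xi_y,\rho(f)\psi)+\sum_{z\le y_0}c_zm_z\,\E_zN=\big(\Xi_y,N\,T^{(y_0-y)/2}\rho(1)\psi\big).
\]
By the Cauchy--Schwarz inequality, the right-hand side has modulus at most $CL^{2/3}\|\Xi_{y_0}\|(\E|N|^2)^{1/2}$. Here $\E$ refers to the rectangle formed by the first $y_0$ rows and their mirror image. By \eqref{norm} and Lemma~\ref{near}, this is an arbitrarily small multiple of $\cM$ when $\eps$ is small. As $\sum_{z\le y_0}m_z=O(\cM)$, replacing $\E_zN$ by the values listed above causes an error of the same kind.

Finally, take real parts. The sides drop out, because $c_z$ is imaginary there, while $f(1)$ and $f(L)$ are real. The first term becomes $(\Xi_y,Q_n\psi)$, which is $o(\cM)$ for fixed $\eps$ by \eqref{norm} and Theorem~\ref{modes}. Letting $L\to\infty$ and then $\eps\to0$ completes the proof.
\end{proof}

\begin{thm}\label{cardy}
Let $L\to\infty$ through odd integers, and let $u$ be even with $\pi u/L\to\theta\in(0,\pi)$. Then, with $\eta=\cos^2(\theta/2)$,
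\[
\lim P(L,u)=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}\int_0^\eta\frac{dt}{(t(1-t))^{2/3}}.
\]
\end{thm}

\begin{proof}
Consider the complex measure on the unit circle which has, for every bottom edge $z$, mass $m_zc_z/2\cM$ at $e^{i\theta_z}$ and the conjugate mass at $e^{-i\theta_z}$. Its total variation is at most $2$, and its real part is a probability measure. By Lemma~\ref{fourier}, every weak limit annihilates $e^{ins}$ for all $n\ge1$. By the theorem of F.~and M.~Riesz, such a limit is $G(e^{is})\,ds/2\pi$ with $G\in H^1$ and $G(0)=1$.

By the table, $\arg G$ equals $-\pi/6$ for $0<s<\theta$ and $\pi/6$ for $\theta<s<\pi$, and it is odd in $s$. In particular $\re G>0$ in the disc, so $\arg G$ is bounded and is determined by its boundary values. Hence
\[
G(z)=\Big(\frac{1-z^2}{1-2z\cos\theta+z^2}\Big)^{1/3},\qquad
\re G(e^{is})=\frac{\sqrt3}2\Big|\frac{\sin s}{\cos s-\cos\theta}\Big|^{1/3}.
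\]
The limit has no atoms, so Theorem~\ref{exact} gives $\lim P(L,u)=\int_\theta^\pi\re G\,ds\big/\int_0^\pi\re G\,ds$. The substitution $t=\cos^2(s/2)$ turns this into $I(\eta)/(I(\eta)+I(1-\eta))$, where
\[
I(\eta)=\int_0^\eta\frac{dt}{(t(1-t)(\eta-t))^{1/3}}.
\]
By Euler's integral, both $I(\eta)$ and $\int_0^\eta(t(1-t))^{-2/3}dt$ are constant multiples of $\eta^{1/3}{}_2F_1(\frac13,\frac23;\frac43;\eta)$. The theorem follows.
\end{proof}

\end{document}
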